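\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\zero}{\boldsymbol{0}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\ALG}{\mathsf{A}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\hat\pi}

\begin{document}

\title[Algorithmic thresholds for FPP in the hypercube]{First passage percolation in the mean field limit: the algorithmic thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how light a path can be found between opposite corners of the $n$-dimensional hypercube with exponential edge weights, by an algorithm which may inspect any edges in any order. In the unoriented model, whose first passage time tends to $\log(1+\sqrt2)\approx0.88$, there is a sharp threshold $\ALG\approx1.46$: larger weights are reached in polynomial time, and smaller ones require exponentially many queries. In the oriented model, whose first passage time tends to $1$, the best weight attainable with $Q$ queries is asymptotic to $e^{-1}\log(n/\log Q)$ for $n^3\le Q\le e^{o(n)}$. In both models we find the exact exponential cost of an extremal path; it is smaller than the $2^{n/2}$ of meeting in the middle. The lower bounds are unconditional and hold for all algorithms. The method also gives the complexity of oracle routing in the percolated hypercube, a question left open by Angel, Benjamini, Ofek and Wieder.
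\end{abstract}

\maketitle

\section{Introduction and main results}

Consider the hypercube $\{0,1\}^n$ with its Hamming distance $d$ and the opposite corners $\zero$ and $\one$. Every edge $f$ carries a weight $\xi_f$, and the weights are independent standard exponentials. In the \emph{unoriented} model a walk may cross an edge in either direction. In the \emph{oriented} model it may only change a coordinate from $0$ to $1$. A \emph{path} is a self-avoiding walk, possibly without edges. We write $|\pi|$ for the number of edges of $\pi$, $\pi[u,z]$ for its portion between $u$ and $z$, and $X_\pi=\sum_{f\in\pi}\xi_f$ for its weight.

The first passage time $m_n$ is the least weight of a path from $\zero$ to $\one$. It satisfies
\begin{equation}\label{lln}
m_n\longrightarrow \EE=\begin{cases}1&\text{in the oriented model,}\\ \log(1+\sqrt2)&\text{in the unoriented model,}\end{cases}
\end{equation}
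in probability and in $L^1$. The oriented limit is due to Fill and Pemantle \cite{FP} and the unoriented one to Martinsson \cite{M1}; see \cite{M2} for $L^1$ convergence in both cases. Kistler, Schertzer and Schmidt \cite{KSS1,KSS2} placed the oriented model in the class of Derrida's random energy model, and proved that its extremal process converges to a Cox process. The geometry of unoriented optimal paths is described in \cite{M1,KS}.

These results concern the paths which exist. As for any mean field glass, one also wants to know which of them can be \emph{found}. An extremal path has $O(n)$ edges, hidden among $n2^{n-1}$. Can it be located without inspecting exponentially many weights? If not, how close can one get, and what does the optimum cost? We answer these questions in both models.

An \emph{algorithm with budget $Q$} queries the weights of at most $Q$ edges, one after the other. Each edge may be chosen anywhere in the cube, as an arbitrary measurable function of the earlier answers and of independent random bits. The algorithm then outputs a path $\out$ from $\zero$ to $\one$ made of queried edges, or it gives up, in which case $X_{\out}=\infty$. No limit is put on computation. Let
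\begin{equation}\label{defA}
\begin{gathered}
v(x)=\inf_{s>0}\frac{xe^{s}+(1-x)e^{-s}}{s},\\
\ALG=\int_0^1\frac{dx}{v(x)}=\frac1e+\frac12\int_1^\infty\frac{s(s+1)e^{-s}}{s\coth s-1}\,ds\approx1.46 .
\end{gathered}
\end{equation}

\begin{teor}[Unoriented threshold]\label{T1}
In the unoriented model, for every $\eps>0$ there are $C,c>0$ such that for all large $n$:
\begin{itemize}
\item[(i)] some polynomial time algorithm with budget $Cn^2$ has $\E X_{\out}\le\ALG+\eps$;
\item[(ii)] every algorithm with budget $e^{cn}$ has $\PP(X_{\out}\le\ALG-\eps)\le e^{-cn}$.
\end{itemize}
\end{teor}

Orientation changes the first passage time by less than $0.12$. For algorithms it makes an unbounded difference.

\begin{teor}[Oriented threshold]\label{T2}
In the oriented model let $n^3\le Q_n\le e^{o(n)}$, and put $\ALG_n=e^{-1}\log(n/\log Q_n)$. For every $\eps>0$ and all large $n$:
\begin{itemize}
\item[(i)] some algorithm with budget $Q_n$ has $\E X_{\out}\le(1+\eps)\ALG_n$;
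\item[(ii)] every algorithm with budget $Q_n$ has $\PP(X_{\out}\le(1-\eps)\ALG_n)\le1/Q_n$.
\end{itemize}
\end{teor}

We turn to the extremal paths. Let $(\sn(t),\cs(t))$ stand for $(t,1)$ in the oriented model and for $(\sinh t,\cosh t)$ in the unoriented one, so that $\sn(\EE)=1$. Put
\begin{equation}\label{defH}
\rho(t)=\sn(t)\cs(\EE-t),\qquad H(t)=-\rho(t)\log\sn(t)-(1-\rho(t))\log\cs(t).
\end{equation}
In the oriented model, $H(t)=-t\log t$. By Lemma \ref{LH} below there is a unique $a\in(0,\EE/2)$ with $H(\EE-a)=H(\EE-2a)$. We call this common value $\kappa_*$.

\begin{teor}[Cost of an extremal path]\label{T3}
In both models the following holds.
\begin{itemize}
\item[(i)] If $\kappa>\kappa_*$, there are $\eps>0$ and an algorithm with budget $e^{\kappa n}$ which, with probability tending to one, queries all edges of all paths from $\zero$ to $\one$ of weight at most $\EE+\eps$. In particular it finds the optimal path.
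\item[(ii)] If $\kappa<\kappa_*$, there is $\eps>0$ such that, for large $n$, every algorithm with budget $e^{\kappa n}$ has $\PP(X_{\out}\le\EE+\eps)\le e^{-\eps n}$.
\end{itemize}
\end{teor}

Numerically, $e^{\kappa_*}\approx1.364$ in the oriented model and $e^{\kappa_*}\approx1.369$ in the unoriented one. Up to a factor $e^{o(n)}$, a single point of the extremal process of \cite{KSS2} is thus as expensive as all of them. Searching independently from both corners up to the middle costs $e^{nH(\EE/2)}=2^{n/2}$, which is not optimal. Part (i) bounds queries, not running time. We do not determine the exact exponential rate for weights strictly between the ground state and the algorithmic threshold.

The method applies to Bernoulli percolation as well. Let the edges of the unoriented cube be open independently with probability $p$, and let a query reveal the state of an edge. Angel, Benjamini, Ofek and Wieder \cite{ABOW} studied \emph{local} algorithms, which only query edges attached to the explored cluster of the source. For $p=n^{-\gamma}$, they showed that the cost of finding an open path is polynomial if $\gamma<1/2$ and at least stretched exponential if $\gamma>1/2$. They asked for a lower bound on \emph{oracle} algorithms, which may query any edge.

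\begin{teor}[Oracle routing]\label{T4}
\leavevmode
\begin{itemize}
\item[(i)] Let $1\le\ell\le n$ be an integer with $2e^3\ell np^2\le1$. An algorithm with budget $Q$ outputs an open path from $\zero$ to $\one$ with probability at most $7(Q+1)^3e^{-\ell}$.
\item[(ii)] If $p=n^{-\gamma}$ with $1/2<\gamma<1$, then some algorithm with budget $\exp O(n^{2\gamma-1}\log^3n)$ does so with probability tending to one.
\end{itemize}
\end{teor}

The cost of routing is therefore $\exp(n^{2\gamma-1+o(1)})$ in this range, and it is exponential in $n$ when $p=O(1/n)$.

The closest earlier results concern trees. The search for light paths on a tree was studied by Aldous \cite{Al} and Pemantle \cite{Pe}. Addario-Berry and Maillard \cite{ABM} found the algorithmic threshold of the continuous random energy model. Like $\ALG$, it is obtained by integrating local speeds of branching random walks, and our polynomial algorithms use the look-ahead strategy of \cite{Al,ABM}. For mixed $p$-spin glasses, the threshold attained in \cite{Su,AMS} is known to be sharp among Lipschitz algorithms \cite{HS}. Union bounds over the queries of an algorithm are used for cliques in \cite{FGNRT}. Tabulating the outer layers of the cube before searching its core also appears, for quantum algorithms, in \cite{Amb}.

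The difficulty on the hypercube is that an algorithm may start many explorations, steer them towards each other, and glue the pieces in any order. We deal with this as follows. \emph{Replay the search, and watch only the path which is eventually returned. At each time its unqueried edges form gaps. The endpoints of a gap are among the few vertices touched so far, whereas its weights are still independent exponentials. A first moment bound therefore applies to all gaps at all times.} It shows that the two ends of a gap cannot approach each other faster than a branching random walk. A new exploration in the middle merely replaces one gap by two, and by concavity this does not help.

\section{Strategy of proof}

Throughout, $n$ is large, and $C$ denotes constants independent of $n$ and of the algorithm. Our first moment bounds are expressed through the kernel
\[
M_t(x,y)=\sum_{\text{walks }\pi\text{ from }x\text{ to }y}\frac{t^{|\pi|}}{|\pi|!}.
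\]
This is the exponential of $t$ times the adjacency matrix, and it factorizes over the coordinates (see \cite{M2}). It vanishes if no walk leads from $x$ to $y$, and otherwise
\begin{equation}\label{kernel}
M_t(x,y)=\sn(t)^{d(x,y)}\cs(t)^{n-d(x,y)}.
\end{equation}
It is nondecreasing in $t$, and $\sum_zM_s(x,z)M_t(z,y)=M_{s+t}(x,y)$. A sum of $\ell$ independent standard exponentials is at most $t$ with probability at most $t^\ell/\ell!$. This gives the following bound.

\begin{lem}\label{first}
The expected number of tuples of edge-disjoint paths $\alpha_i$ from $x_i$ to $y_i$ with $X_{\alpha_i}\le t_i$ is at most $\prod_iM_{t_i}(x_i,y_i)$.
\end{lem}

Fix an integer $L\ge e^2(\ALG+2)$. There are at most $n^{Ln}$ paths with $Ln$ edges starting at $\zero$, so
\begin{equation}\label{length}
\PP\big(\text{some path }\pi\text{ from }\zero\text{ has }|\pi|\ge Ln,\ X_\pi\le\ALG+2\big)\le e^{-n}.
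\end{equation}

Now fix an algorithm with budget $Q$. We may assume that it never repeats a query. Let $\F_q$ be generated by its random bits and its first $q$ answers. An edge is \emph{fresh} at time $q$ if it is not among the first $q$ queries. A vertex is \emph{known} at time $q$ if it is $\zero$, $\one$, or an endpoint of one of these queries. Given $\F_q$, the fresh weights are independent standard exponentials, so Lemma \ref{first} holds conditionally for fresh paths. Moreover,
\begin{equation}\label{triples}
\#\{(q,x,y):\ 0\le q\le Q,\ x,y\text{ known at time }q\}\le4(Q+1)^3.
\end{equation}
A subpath of $\out$ is a \emph{gap} if, at some time, all its edges are fresh and both its endpoints are known. For instance, $\out$ itself is a gap at time $0$. The next lemma is deterministic.

\begin{lem}[Splitting]\label{split}
Let $\ell\ge0$ be an integer. A gap $\Gamma$ with $|\Gamma|>2\ell$ is a concatenation $\Gamma=\alpha\,\Gamma_1\,f\,\Gamma_2\,\beta$, where $f$ is an edge, $\Gamma_1,\Gamma_2$ are gaps, and
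\[
|\alpha|,|\beta|\le\ell,\qquad|\alpha|+|\Gamma_1|\ge\ell,\qquad|\Gamma_2|+|\beta|\ge\ell.
\]
\end{lem}

\begin{proof}
Remove $\ell$ edges from each end of $\Gamma$. Let $f$ be the first of the remaining edges to be queried, and $q$ the time of this query. Let $\Gamma_1$ and $\Gamma_2$ be the longest subpaths of $\Gamma$, immediately before and after $f$, which are fresh at time $q$. Each of their endpoints lies on a queried edge or is an endpoint of $\Gamma$, hence is known at time $q$. Together with $f$ they cover all edges which were not removed.
\end{proof}

The lower bounds of Theorems \ref{T1} and \ref{T2} follow by iterating this lemma together with a \emph{speed limit}. We begin with the unoriented model. The infimum in \eqref{defA} is attained at the point $s=s(x)\ge1$ determined by
\[
x=\frac{(s+1)e^{-s}}{2(s\cosh s-\sinh s)},\qquad\text{and then}\qquad\frac1{v(x)}=s\cosh s-\sinh s.
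\]
Integration by parts gives the second formula for $\ALG$. The function $s(x)$ is decreasing, while $v$ is increasing and Lipschitz on $[\eta,1]$ for each $\eta>0$. Fix $\eta\in(0,1)$ and put
\[
\phi(h)=\int_0^h\frac{dx}{v(x\vee\eta)}.
\]
Since $\phi$ is increasing and concave, $\phi(d(x,y)/n)$ is a metric. We write $\Phi(\Gamma)$ for the distance in this metric between the endpoints of a path $\Gamma$.

\begin{prop}[Unoriented speed limit]\label{speedU}
There is $C_\eta$ such that, for small $\delta>0$, large $n$ and $Q\le e^{\delta^2n}$, the following holds with probability at least $1-e^{-\delta^2n}$. Whenever $\Gamma=\alpha\,\Gamma'\beta$ is a gap and $|\alpha|+|\beta|\le2\delta n$,
\[
\Phi(\Gamma)\le\Phi(\Gamma')+X_\alpha+X_\beta+C_\eta\delta^2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Choose $\eta$ with $\phi(1)\ge\ALG-\eps/2$, and let $\ell=\lfloor\delta n\rfloor$. On the event of Proposition \ref{speedU}, we claim that every gap satisfies
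\begin{equation}\label{claimU}
\Phi(\Gamma)\le X_\Gamma+(C_\eta+1)\delta^2S(|\Gamma|),\qquad S(k)=\max\{1,\,4k/\ell-3\}.
\end{equation}
If $k=|\Gamma|\le2\ell$, this is the proposition with $\alpha=\Gamma$. If $k>2\ell$, split $\Gamma$ by Lemma \ref{split}. Since $\Phi(f)\le\delta^2$ for large $n$, the proposition and the triangle inequality give
\[
\Phi(\Gamma)\le\Phi(\Gamma_1)+\Phi(\Gamma_2)+X_\alpha+X_\beta+(C_\eta+1)\delta^2 .
\]
The lengths $k_i=|\Gamma_i|$ satisfy $k_1+k_2\le k$ and $k_i<k-\ell$. If at least one of them is at least $\ell$, then $1+S(k_1)+S(k_2)\le4k/\ell-5$. Otherwise this sum equals $3$. In both cases it is at most $S(k)$, and \eqref{claimU} follows by induction on $k$.

By \eqref{length} we may assume that $|\out|\le Ln$ whenever $X_{\out}\le\ALG$. Applying \eqref{claimU} to $\out$ then yields $X_{\out}\ge\phi(1)-5L(C_\eta+1)\delta$. This exceeds $\ALG-\eps$ if $\delta$ is small. Take $c=\delta^2/2$.
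\end{proof}

\begin{prop}[Oriented speed limit]\label{speedO}
Let $0<\eps\le1/12$, $Q\ge n$ and $j_0=7\eps^{-1}\log Q$. The following holds with probability at least $1-1/Q$. Whenever $\Gamma=\alpha\,\Gamma'\beta$ is a gap and $j=|\alpha|+|\beta|\ge j_0$,
\[
X_\alpha+X_\beta\ge\frac{1-\eps}{e}\cdot\frac{j}{|\Gamma|}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Put $k_0=j_0/\eps$ and $c=(1-\eps)(1-4\eps)/e$. On the event of Proposition \ref{speedO}, we show by induction that every gap with $k\ge1$ edges has weight at least $c\log(k/k_0)$. This is trivial for $k\le k_0$.

For $k>k_0$, split the gap with $\ell=\lceil\eps k\rceil\ge j_0$. Let $k_i=|\Gamma_i|$, and say $k_1\ge k_2$. It suffices to show that the edges outside $\Gamma_1$ have total weight at least $c\log(k/k_1)$.

Suppose first that $k_2\le\ell$. Then $j=k-k_1$ satisfies $\ell\le j\le3\ell+1\le4\eps k$. By the proposition, the weight outside $\Gamma_1$ is at least $(1-\eps)j/(ek)$. This is enough, because $\log(k/k_1)\le(j/k)/(1-4\eps)$.

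Suppose next that $k_2>\ell$. The proposition, applied to the whole gap $\Gamma_2$, gives $X_{\Gamma_2}\ge(1-\eps)/e\ge c$. This is enough, because $k_1\ge(1-3\eps)k/2\ge k/e$.

Thus $X_{\out}\ge c\log(n/\log Q_n)-c\log(7/\eps^2)$. Since $n/\log Q_n\to\infty$ and $\eps$ is arbitrary, the claim follows.
\end{proof}

The speed limits are attained by a bounded look-ahead, which we call a \emph{sweep}. A step is \emph{forward} if it decreases the distance to $\one$, and \emph{backward} otherwise. A sweep has parameters $\mu_+>0$, $\mu_-\ge0$, $\lambda,N>0$ and integers $r,D$. It builds a tree of depth $r$ rooted at the current position, by expanding vertices one at a time. Call a vertex \emph{used} if it belongs to this tree or to an earlier one.

To expand $u$, we query the edges to its unused forward neighbours, and adopt as children the endpoints of the $D$ lightest. If $\mu_->0$, we do the same for the unused backward neighbours. Vertices at depth $r$ are leaves and are not expanded. For a leaf, let $W$ be the weight of the tree path leading to it, and $P$ the decrease of the distance to $\one$ along this path. The sweep ends by moving to the leaf which minimizes $NW-\lambda P$ subject to $P\ge1$.

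In a sequence of sweeps no vertex is expanded twice, and unused vertices have never been expanded. Hence each expansion examines only fresh edges. Let
\[
v(\mu_+,\mu_-)=\inf_{s>0}\frac{\mu_+e^s+\mu_-e^{-s}}{s},
\]
a continuous function on $\{\mu_+>0,\mu_-\ge0\}$.

\begin{prop}[Sweeps]\label{sweep}
If $\lambda>1/v(\mu_+,\mu_-)$, there are $r,D$ with the following property, for every $N$. Suppose that each vertex to be expanded is guaranteed to have at least $\mu_+N+D$ unused forward neighbours and, if $\mu_->0$, at least $\mu_-N+D$ unused backward neighbours. Then, conditionally on the past, the chosen leaf satisfies $\E[NW-\lambda P]\le0$.
\end{prop}

For Theorem \ref{T3} the factor $Q^3$ in \eqref{triples} is too wasteful, and we need the shape of the light paths. A path $\pi$ from $\zero$ to $\one$ is \emph{$\delta$-straight} if $X_\pi\le\EE+\delta$ and
\[
\big|d(u,z)/n-\rho(X_{\pi[u,z]})\big|\le\delta\qquad\text{whenever $u$ precedes $z$ on $\pi$.}
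\]
The profile $\rho$ of optimal paths is known from \cite{M1,KS}. We need it for all light paths at once.

\begin{prop}[Straightness]\label{straight}
For every $\delta>0$ there is $\eps>0$ such that, with probability at least $1-e^{-\eps n}$, all paths from $\zero$ to $\one$ of weight at most $\EE+\eps$ are $\delta$-straight.
\end{prop}

On a straight path, two vertices separated by weight $t$ have $M_t\approx e^{-nH(t)}$. We will see that the corresponding initial and final segments compete with about $e^{nH(t)}$ other pairs of segments. An algorithm which extends each end separately by weight $a$ pays $e^{nH(\EE-a)}$. If it then combines the two lists, it faces $e^{nH(\EE-2a)}$ candidate pairs, and it has skipped the maximum of $H$. The definition of $\kappa_*$ balances these two costs. For the converse, we consider the first query which hits the central part of $\out$.

\section{Proofs}

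\subsection{The speed limits}

\begin{proof}[Proof of Proposition \ref{speedU}]
Constants may depend on $\eta$. Let $x,y$ be the endpoints of $\Gamma$, and $x',y'$ those of $\Gamma'$. Put $h=d(x,y)/n$ and $h'=d(x',y')/n$, so that $h-h'\le2\delta$. The function $\phi$ is Lipschitz with constant $\Lambda=1/v(\eta)$. There is thus nothing to prove unless $h'<h$ and $X_\alpha+X_\beta\le2\Lambda\delta$. Round $X_\alpha$ and $X_\beta$ up to multiples $w_1,w_2$ of $1/n$. Then $w=w_1+w_2\le3\Lambda\delta$.

Now fix $q$, two vertices $x,y$ known at time $q$, and such values $w_1,w_2$. Let $s=s(h\vee\eta)\in[1,s(\eta)]$ and $\bar v=v(h\vee\eta)$. A coordinate changes its contribution to the distance exactly when the two walks together flip it an odd number of times. Hence
\begin{align*}
&\sum_{x',y'}M_{w_1}(x,x')M_{w_2}(y',y)\,e^{s(d(x,y)-d(x',y'))}\\
&\qquad=(\cosh w+e^s\sinh w)^{hn}(\cosh w+e^{-s}\sinh w)^{(1-h)n}\\
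&\qquad\le\exp\big(nw(he^s+(1-h)e^{-s})+Cnw^2\big)\le\exp\big(nsw\bar v+C_1\delta^2n\big).
\end{align*}
Consider the event that there are edge-disjoint fresh paths from $x$ to some $x'$ and from some $y'$ to $y$, of weights at most $w_1$ and $w_2$, with $h-h'>w\bar v+(C_1+5)\delta^2$. By Lemma \ref{first} and $s\ge1$, its probability given $\F_q$ is at most $e^{-5\delta^2n}$. By \eqref{triples} there are at most $e^{4\delta^2n}$ choices of $(q,x,y,w_1,w_2)$.

So with probability at least $1-e^{-\delta^2n}$ none of these events occurs. In that case, since $\phi'$ is Lipschitz and $\phi'(h)=1/\bar v$,
\[
\phi(h)-\phi(h')\le\frac{h-h'}{\bar v}+C\delta^2\le w+C\delta^2\le X_\alpha+X_\beta+C\delta^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{speedO}]
Fix $q$, two known vertices $x\le y$ at distance $k$, and $j\in[j_0,k]$. In the subcube between $x$ and $y$, there are at most $(j+1)k^j$ pairs consisting of a path from $x$ and a path to $y$ with $j$ edges in total. Given $\F_q$, a fresh edge-disjoint pair has weight at most $w=(1-\eps)j/(ek)$ with probability at most $(ew/j)^j$. The conditional probability that some such pair is this light is thus at most $(n+1)e^{-\eps j_0}$. Summing over $j$ and using \eqref{triples}, the total probability is at most $4(Q+1)^5Q^{-7}\le1/Q$.
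\end{proof}

\subsection{Attaining the thresholds}

We use the Hammersley--Kingman--Biggins theorem in the form of \cite[Theorem 1.3]{Shi}. Consider a branching random walk $V$ on the real line, with possibly infinite offspring, and let $\psi(\theta)=\log\E\sum_{|u|=1}e^{-\theta V(u)}$. If $\psi(0)>0$ and $\psi(\theta)<\infty$ for some $\theta>0$, then almost surely on survival
\begin{equation}\label{HKB}
\lim_{r\to\infty}\frac1r\inf_{|u|=r}V(u)=-\inf_{\theta>0}\frac{\psi(\theta)}{\theta}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{sweep}]
Consider an infinite tree in which every vertex has forward and backward children. The weights of the edges leading to them form independent Poisson processes on $(0,\infty)$, of rates $\mu_+$ and $\mu_-$. Let $\widetilde W(u)$ be the weight of the ancestral line of $u$, and $P(u)$ its number of forward steps minus its number of backward steps. Then $V=\widetilde W-\lambda P$ is a branching random walk, with
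\[
\psi(\theta)=\log\frac{\mu_+e^{\theta\lambda}+\mu_-e^{-\theta\lambda}}{\theta}\ge\log\big(\lambda v(\mu_+,\mu_-)\big)>0 .
\]
Also $\psi(\theta)/\theta\to\lambda$ as $\theta\to\infty$. The limit in \eqref{HKB} is therefore negative.

Let $Y_r$ be the infimum of $V(u)$ over $|u|=r$ with $P(u)\ge1$. Since $V<0$ forces $P\ge1$, the ratio $Y_r/r$ has the same limit. It is at least $-\lambda$. Following the first forward child at each step shows that it is at most an average of $r$ independent exponentials of rate $\mu_+$. By uniform integrability, $\E Y_r<0$ for some $r$. By monotone convergence, the expectation remains negative if we keep only the first $D$ children of each kind, with $D$ large.

In a sweep, the $j$-th smallest of $m\ge\mu_\pm N+D$ fresh weights equals $\sum_{i\le j}E_i/(m-i+1)$, where the $E_i$ are standard exponentials, independent of each other and of the past. For $j\le D$, this is at most $1/N$ times the $j$-th point $\sum_{i\le j}E_i/\mu_\pm$ of a Poisson process of rate $\mu_\pm$. The tree of the sweep can thus be coupled with the truncated tree above so that $NW\le\widetilde W$ at every leaf.
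\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
Fix a small $\eta>0$. Write $\xi_f=\min\{\xi^0_f,\xi^1_f,\xi^2_f\}$, with independent exponentials of rates $\eta$, $\eta$ and $1-2\eta$. On querying $f$, the algorithm can sample this triple from its conditional law given $\xi_f$. It therefore has three independent environments at its disposal, each of which dominates $\xi$. We construct a walk to $\one$ and erase its loops at the end. Let $k$ be the current distance to $\one$.

\emph{First phase: $k>\eta^6n$.} We perform sweeps with $N=n$ in the standard exponential environment $(1-2\eta)\xi^2$. Cover $[\eta^6,1]$ by finitely many intervals $[x_-,x_+]$ of length at most $\zeta$. When $k/n\in[x_-,x_+]$, use
\[
\mu_+=x_--\zeta,\qquad\mu_-=(1-x_+-\zeta)^+,\qquad\lambda=1/v(\mu_+,\mu_-)+\zeta,
\]
with $r,D$ from Proposition \ref{sweep}. If $\zeta$ is small, then $\mu_+>0$ and $\lambda\le1/v(x)+\eta$ on $[x_-,x_+]$.

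Let $\bar r$ be the largest of the depths. The distance from the root to $\one$ decreases at every sweep, so only the last $2\bar r+2$ trees can contain a neighbour of the vertex being expanded. These trees have bounded size. That vertex thus has $k-O(1)$ unused forward neighbours and $n-k-O(1)$ unused backward ones, and Proposition \ref{sweep} applies.

Since $v$ is increasing, a sweep from distance $k$ to distance $k'$ has
\[
\frac{\lambda P}{n}\le\int_{k'/n}^{k/n}\Big(\frac1{v(x)}+\eta\Big)dx .
\]
There are at most $n$ sweeps. Summing over them, the first phase has expected weight at most $(\ALG+\eta)/(1-2\eta)$, and it uses $O(n^2)$ queries.

\emph{Second phase: $1\le k\le\eta^6n$.} We pass from distance $k$ to $k-1$ by one backward step and two forward steps, in the environment $\xi^{k\bmod2}$. Such a move examines only the two layers of edges adjacent to level $k$, so all the weights it sees are new.

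Put $y=(n/k)^{1/3}$, $j_1=\lceil y^2\rceil$ and $j_2=\lceil y\rceil$. Keep the $j_1$ lightest of the $n-k$ backward edges. From their endpoints there are $j_1k$ forward edges which do not return to the starting point, and these lead to distinct vertices. Keep the $j_2$ lightest of them. From their endpoints there are $j_2k$ forward edges. Choose the lightest, together with the two kept edges leading to it.

For $j\le m/2$, the $j$-th smallest of $m$ standard exponentials has mean at most $2j/m$. The expected weight of the move is therefore at most
\[
\frac1\eta\Big(\frac{2j_1}{n-k}+\frac{2j_2}{j_1k}+\frac1{j_2k}\Big)\le\frac{C}{\eta\,(nk^2)^{1/3}},
\]
with an absolute constant $C$. The sum over $k\le\eta^6n$ is at most $3C\eta$, and each move uses $O(n)$ queries. Both phases run in polynomial time. Choosing $\eta$ small concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
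Fix a small $\eta>0$, and let $k_0=\lfloor\frac12\log_2Q_n\rfloor$, which tends to infinity. While the distance $k$ to $\one$ exceeds $k_0$, perform sweeps with
\[
N=k,\qquad\mu_+=1-\eta,\qquad\mu_-=0,\qquad\lambda=\frac1{e(1-2\eta)}.
\]
Proposition \ref{sweep} applies, because $v(\mu_+,0)=e\mu_+$ and each expanded vertex has $k-O(1)$ unused forward neighbours. Every sweep advances by exactly $r$ levels, at expected weight at most $\lambda r/k\le\lambda\log(k/(k-r))$. Together the sweeps use $O(n^2)$ queries, and their expected weight is at most $\lambda\log(n/(k_0-r))$.

The remaining subcube has dimension at most $k_0$, and all its edges are fresh. Query them, at a cost of at most $k_02^{k_0}\le Q_n/2$, and follow the optimal path. By \eqref{lln} its expected weight is at most $\sup_k\E m_k<\infty$. Altogether $\E X_{\out}\le\ALG_n/(1-2\eta)+O(1)$, and $\ALG_n\to\infty$.
\end{proof}

\subsection{Finding the extremal paths}

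From here on both models are treated together.

\begin{lem}\label{LH}
The function $H$ is strictly concave on $[0,2]$, and $H(0)=H(\EE)=0$. There is a unique $a\in(0,\EE/2)$ with $H(\EE-a)=H(\EE-2a)$. With $b=\EE-2a$ we have $H\le\kappa_*$ on $[0,b]\cup[\EE-a,2]$, and $\kappa_*<H(\EE/2)=\frac12\log2$.
\end{lem}

\begin{proof}
In the oriented model $H'(t)=-\log t-1$. In the unoriented model $\rho'(t)=\cosh(2t-\EE)$, and differentiation gives
\begin{align*}
H'(t)&=\cosh(2t-\EE)\log\coth t-\sqrt2,\\
\tfrac12H''(t)&=\sinh(2t-\EE)\log\coth t-\frac{\cosh(2t-\EE)}{\sinh2t}.
\end{align*}
The last expression is negative, since $0<\log\coth t=\operatorname{arsinh}(1/\sinh2t)\le1/\sinh2t$. In both models $H'(\EE/2)<0$, so the maximizer $t_0$ of $H$ lies in $(0,\EE/2)$.

Any solution $a$ must satisfy $\EE-2a<t_0$. On $[(\EE-t_0)/2,\EE/2]$, the function $a\mapsto H(\EE-2a)-H(\EE-a)$ decreases strictly from a positive to a negative value. This gives existence and uniqueness. The remaining inequalities follow from $b<t_0<\EE/2<\EE-a$, and the values of $H$ are computed directly.
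\end{proof}

\begin{proof}[Proof of Proposition \ref{straight}]
Let $\eps\le\delta$ and $t=\EE+2\eps$. Suppose that a path $\pi$ with $X_\pi\le\EE+\eps$ violates straightness at $u,z$. Round $X_{\pi[\zero,u]}$ and $X_{\pi[u,z]}$ up to multiples $w_1,w_2$ of $1/n$. The rest of $\pi$ then has weight at most $w_3=t-w_1-w_2$.

The measure $M_{w_1}(\zero,u)M_{w_2}(u,z)M_{w_3}(z,\one)$ on pairs $(u,z)$ has total mass $\sn(t)^n\le e^{C\eps n}$. It is a product over the coordinates. Under its normalization, $d(u,z)$ is binomial with $n$ trials and success probability
\[
\frac{\sn(w_2)\cs(t-w_2)}{\sn(t)}=\rho(w_2)+O(\eps).
\]
If $\eps$ is small compared to $\delta$, a violation requires $d(u,z)/n$ to deviate from its mean by at least $\delta/2$. By Lemma \ref{first}, Hoeffding's inequality and a sum over $w_1,w_2$, the probability of a violation is at most $Cn^2e^{C\eps n-\delta^2n/2}$. Take for $\eps$ a small multiple of $\delta^2$.
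\end{proof}

We record some consequences of straightness. Since $\rho'\ge1$, $\rho(0)=0$ and $\rho(\EE)=1$, a $\delta$-straight path has $|X_\pi-\EE|\le\delta$, and each of its edges has weight at most $2\delta$.

Next, $\rho$ is Lipschitz on $[0,2]$ and $|H'(t)|\le C(1+|\log t|)$. On $[\delta,2]$, both $|\log\sn|$ and $|\log\cs|$ are $O(\log(1/\delta))$. By \eqref{kernel}, there is therefore an absolute constant $C_0$ such that, for small $\delta$, the number $\omega=C_0\delta\log(1/\delta)$ has the following properties.
\begin{itemize}
\item[(a)] If $s,t\in[0,2]$ and $|s-t|\le10\delta$, then $|H(s)-H(t)|\le\omega$.
\item[(b)] Let $u$ precede $z$ on a $\delta$-straight path $\pi$. If $t\ge\delta$ and $|t-X_{\pi[u,z]}|\le10\delta$, then $\big|n^{-1}\log M_t(u,z)+H(t)\big|\le\omega$.
\item[(c)] $\sn(\EE+4\delta)\le e^{\omega/4}$.
\end{itemize}
For a path $\alpha$, let $\langle\alpha\rangle$ be the least positive multiple of $\delta$ which is at least $X_\alpha$.

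\begin{proof}[Proof of Theorem \ref{T3}(i)]
Consider a pair of edge-disjoint paths, $\alpha$ from $\zero$ to some $z$ and $\beta$ from some $y$ to $\one$. Call it \emph{promising} if
\[
t=\EE+4\delta-\langle\alpha\rangle-\langle\beta\rangle>0\qquad\text{and}\qquad M_t(z,y)\ge e^{-n(\kappa_*+2\omega)}.
\]
Whenever the edges queried so far contain a promising pair, the algorithm queries all edges at its tips $z$ and $y$. When no new query arises, it outputs the lightest path from $\zero$ to $\one$ among the queried edges.

By Lemma \ref{first}, the expected number of promising pairs with $\langle\alpha\rangle=t_1$ and $\langle\beta\rangle=t_2$ is at most
\[
e^{n(\kappa_*+2\omega)}\sum_{z,y}M_{t_1}(\zero,z)M_t(z,y)M_{t_2}(y,\one)=e^{n(\kappa_*+2\omega)}\sn(\EE+4\delta)^n .
\]
There are $O(\delta^{-2})$ values of $(t_1,t_2)$, and each pair causes at most $2n$ queries. By (c) and Markov's inequality, the number of queries is at most $e^{n(\kappa_*+3\omega)}$ with probability tending to one. Choose $\delta$ with $\kappa_*+3\omega<\kappa$, and give up if the budget is exceeded.

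Now let $\pi$ be $\delta$-straight, $\alpha=\pi[\zero,z]$ and $\beta=\pi[y,\one]$, where $z$ precedes or equals $y$. Then $t-X_{\pi[z,y]}\in[\delta,5\delta]$. By (b), the pair is promising as soon as $H(t)\le\kappa_*+\omega$. By Lemma \ref{LH} and (a), this holds in two cases:
\begin{itemize}
\item one of $\alpha,\beta$ has no edges and the other has weight at most $a+2\delta$, for then $t\ge\EE-a$;
\item both have weight at least $a$, for then $t\le b+4\delta$.
\end{itemize}
By the first case the algorithm discovers, edge by edge, the shortest initial and final segments of $\pi$ of weight at least $a$. By the second case it then discovers the rest. So it queries every $\delta$-straight path. Proposition \ref{straight} and \eqref{lln} complete the proof.
\end{proof}

\subsection{The cost of the first hit}

It remains to prove Theorem \ref{T3}(ii). The idea is that, even if all light initial and final segments are given for free, no single vertex is likely to lie on a connection between them. Put
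\[
\theta(t)=\min\{H(t),H(t+a)\},\qquad t\in[0,1].
\]
This function is concave, $\theta(0)=0$ and $\theta(b)=\kappa_*$. Hence $\theta(t)+\theta(b-t)\ge\kappa_*$ on $[0,b]$. By (a),
\begin{equation}\label{theta}
\theta(t_1)+\theta(t_2)\ge\kappa_*-2\omega\qquad\text{if }t_1,t_2\ge0\text{ and }|t_1+t_2-b|\le7\delta .
\end{equation}

Fix a vertex $z$ and $t\in(0,1]$. A vertex $x$ is a \emph{$(z,t)$-entrance} if there is a path $\alpha$ from $\zero$ to $x$, called a \emph{witness}, with $X_\alpha\le a$ and
\begin{equation}\label{entrance}
M_{t+X_{\alpha[u,x]}}(u,z)\le e^{-n(\theta(t)-\omega)}\qquad\text{for all vertices }u\text{ of }\alpha .
\end{equation}
Symmetrically, $y$ is a \emph{$(z,t)$-exit} if there is a path $\beta$ from $y$ to $\one$ with $X_\beta\le a$ and $M_{t+X_{\beta[y,u]}}(z,u)\le e^{-n(\theta(t)-\omega)}$ for all vertices $u$ of $\beta$. Let
\[
R^-(z,t)=\sum_{\text{entrances }x}M_t(x,z),\qquad R^+(z,t)=\sum_{\text{exits }y}M_t(z,y).
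\]
Both sums are nonincreasing functions of the weights.

\begin{lem}\label{crowd}
With probability at least $1-2e^{-\omega n/2}$, we have $R^\pm(z,t)\le e^{-n(\theta(t)-2\omega)}$ for every multiple $t\in(0,1]$ of $\delta$ and every vertex $z$ which lies on a path from $\zero$ to $\one$ of weight at most $\EE+\delta$.
\end{lem}

\begin{proof}
Fix a path $\pi$ from $\zero$ to $\one$ with $|\pi|\le Ln$, a vertex $z$ on it, and $t$. Condition on the weights of $\pi$. For $u\in\pi$, let $\tau(u)$ be the largest $\tau\in[0,a]$ with $M_{t+\tau}(u,z)\le e^{-n(\theta(t)-\omega)}$, if there is one.

Let $x$ be an entrance with witness $\alpha$, and let $u$ be the last vertex of $\alpha$ on $\pi$. By \eqref{entrance}, $\tau(u)$ exists and $X_{\alpha[u,x]}\le\tau(u)$. Moreover $\alpha[u,x]$ contains no edge of $\pi$. The conditional expectation of $R^-(z,t)$ is therefore at most
\[
\sum_{u}\sum_xM_{\tau(u)}(u,x)M_t(x,z)=\sum_uM_{t+\tau(u)}(u,z)\le(Ln+1)e^{-n(\theta(t)-\omega)},
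\]
where $u$ runs over the vertices of $\pi$ for which $\tau(u)$ exists. The same bound holds for $R^+$.

By Markov's inequality, the asserted bound fails at $(z,t)$ with conditional probability at most $2(Ln+1)e^{-\omega n}$. By (c), the expected number of paths of weight at most $\EE+\delta$ is at most $e^{\omega n/4}$. Sum over $\pi$, $z$ and $t$, and use \eqref{length} to discard the longer paths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
Choose $\delta$ small, with $\kappa+7\omega<\kappa_*$, and take $\eps$ from Proposition \ref{straight}. Suppose that $X_{\out}\le\EE+\eps$. Outside an event of exponentially small probability, $\out$ is $\delta$-straight and the conclusion of Lemma \ref{crowd} holds. We assume both.

Let $x$ be the last vertex of $\out$ with $X_{\out[\zero,x]}\le a$, and $y$ the first with $X_{\out[y,\one]}\le a$. The central part $\sigma=\out[x,y]$ has weight in $[b-\delta,b+5\delta]$. Let query number $q+1$ be the first to hit $\sigma$, and let $z$ be an endpoint of that edge. Then $\sigma$ is fresh at time $q$. Put
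\[
t_1=\langle\sigma[x,z]\rangle,\qquad t_2=\langle\sigma[z,y]\rangle,
\]
so that \eqref{theta} applies.

For $u\in\out[\zero,x]$, the number $t_1+X_{\out[u,x]}$ lies in $[t_1,t_1+a]$ and is within $\delta$ of $X_{\out[u,z]}$. On this interval $H\ge\theta(t_1)$, by concavity. Thus (b) shows that $x$ is a $(z,t_1)$-entrance with witness $\out[\zero,x]$. Likewise $y$ is a $(z,t_2)$-exit. Both witnesses avoid the edges of $\sigma$.

We now bound the probability of such a configuration. Fix $q$ and $t_1,t_2$, and let $z$ be one of the two endpoints of query number $q+1$. This vertex is $\F_q$-measurable. Let
\[
\mathcal B=\big\{R^-(z,t_1)\le e^{-n(\theta(t_1)-2\omega)},\ R^+(z,t_2)\le e^{-n(\theta(t_2)-2\omega)}\big\}.
\]
For a path $\sigma$ from some $x$ through $z$ to some $y$, fresh at time $q$, define two events:
\begin{itemize}
\item $\mathcal L_\sigma$: $X_{\sigma[x,z]}\le t_1$ and $X_{\sigma[z,y]}\le t_2$;
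\item $\mathcal W_\sigma$: $x$ is a $(z,t_1)$-entrance and $y$ is a $(z,t_2)$-exit, with witnesses avoiding the edges of $\sigma$.
\end{itemize}
Condition on $\F_q$ and on all weights off $\sigma$, which determine $\mathcal W_\sigma$. The weights on $\sigma$ are independent, $\mathcal L_\sigma$ is decreasing in them, and $\mathcal B$ is increasing. By Harris' inequality the last two events are negatively correlated. Therefore
\[
\PP(\mathcal L_\sigma\cap\mathcal W_\sigma\cap\mathcal B\mid\F_q)\le\PP(\mathcal L_\sigma\mid\F_q)\,\PP(x\text{ entrance},\ y\text{ exit},\ \mathcal B\mid\F_q).
\]
We sum over $\sigma$, first for fixed $x,y$ by means of Lemma \ref{first}, and then over $x,y$. By \eqref{theta}, the result is at most
\[
\E\big[R^-(z,t_1)R^+(z,t_2);\,\mathcal B\mid\F_q\big]\le e^{-n(\theta(t_1)+\theta(t_2)-4\omega)}\le e^{-n(\kappa_*-6\omega)}.
\]
There are at most $2\delta^{-2}e^{\kappa n}$ choices of $(q,z,t_1,t_2)$, so the total probability is at most $2\delta^{-2}e^{-\omega n}$. Decreasing $\eps$ if necessary, the theorem follows.
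\end{proof}

\section*{Appendix: routing in the percolated hypercube}

\begin{proof}[Proof of Theorem \ref{T4}(i)]
Fresh edges and gaps are defined as before. By Lemma \ref{split} with parameter $0$, a gap with $k$ edges contains a shorter gap with at least $(k-1)/2$ edges. Since $|\out|\ge n\ge\ell$, iteration produces a gap whose length $k$ lies in $[\ell,2\ell]$.

By \eqref{kernel} with $t=\sqrt{k/n}$, the number of walks of length $k$ between two given vertices is at most
\[
k!\,t^{-k}(\cosh t)^n\le k^kt^{-k}e^{nt^2/2}=(enk)^{k/2}.
\]
Given $\F_q$, two known vertices are thus joined by a fresh open path of length $k$ with probability at most $(enkp^2)^{k/2}\le e^{-k}$. Sum over $k\ge\ell$ and use \eqref{triples}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(ii)]
Let $\ell=\lceil\log^2n/(np^2)\rceil$, so that $\ell p\to0$. We show that two given neighbours are joined by an open path of length $2\ell+1$ with probability $1-o(1/n)$. It then suffices to query all edges within distance $\ell+1$ of a fixed shortest path from $\zero$ to $\one$. There are $n^{O(\ell)}$ of these, which is the claimed budget. Short detours between neighbours are also the tool for $\gamma<1/2$ in \cite{AB,ABOW}.

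Say that the neighbours differ in the first coordinate. Consider the paths which flip a set $S$ of $\ell$ other coordinates in some order, then flip the first coordinate, and then flip $S$ back in some order. Such a path consists of a rung and two legs. The legs lie in disjoint copies of the $(n-1)$-cube, and each is a chain from $\emptyset$ to $S$. With $(m)_i$ denoting the falling factorial, the expected number of open paths of this kind is
\[
\mu=(n-1)_\ell\,\ell!\,p^{2\ell+1}.
\]

Fix one such path $\pi$. Let $\Delta$ be the sum of $p^{|\pi'\setminus\pi|}$ over all such paths $\pi'$ sharing an edge with $\pi$, including $\pi$ itself. By symmetry, $\Delta$ does not depend on $\pi$. Janson's inequality \cite[Theorem 2.18]{JLR} bounds the probability that none of the paths is open by $e^{-\mu/\Delta}$.

Let $i$ and $j$ be the highest levels at which the two legs of $\pi'$ meet the corresponding legs of $\pi$. Then $\max\{i,j\}\ge1$. Below its highest meeting point, a leg of $\pi'$ consists of edges of $\pi$ and of bypasses with $k\ge2$ new edges. A bypass between two given points can be chosen in at most $k!$ ways. The lower part of each leg thus contributes a factor of at most
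\[
\Big(1+\sum_{k=2}^\ell k!\,p^k\Big)^\ell\le(1+4p^2)^\ell\le2 .
\]
If $j\le i<\ell$, the upper parts can be chosen in at most $(n-1-i)_{\ell-i}(\ell-j)!$ ways, and all their $2\ell-i-j+1$ edges are new. The contribution of $(i,j)$ to $\Delta/\mu$ is therefore at most
\[
\frac{4}{(n-1)_i\,(\ell)_j\,p^{i+j}}\le4\Big(\frac{np}2\Big)^{-(i-j)}\Big(\frac{n\ell p^2}{2e}\Big)^{-j}.
\]
The case $i\le j<\ell$ is symmetric. The only other case is $i=j=\ell$, which contributes at most $4/\mu\le4p^{-1}(n\ell p^2/2e)^{-\ell}$. Each of $np$, $n\ell p^2$ and $\ell$ is at least $\log^2n$. Summing gives $\Delta/\mu\le C/\log^2n$, so $e^{-\mu/\Delta}=o(1/n)$.
\end{proof}

\end{document}
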